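\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{warning}[theorem]{Warning}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Pn}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Kur}{\operatorname{Kur}}

\title[Transcendental Kuranishi Spaces]{Irrational Monomials and Murphy's Law: Transcendental Kuranishi Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

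\begin{document}

\begin{abstract}
In this paper, we prove an \emph{exponential Murphy's law}: up to smooth factors, every analytic germ defined by integer polynomials in the variables $x_j$ and $e^{2i\pi x_j}$ is the Kuranishi space of a simply connected compact complex manifold. The exponential is supplied by the moduli of LVM manifolds, where the irrational monomials of quantum toric geometry appear as incidence conditions on rational curves.

As a consequence, we answer two questions of Vakil: the singularity $xy(y-x)(y-\pi x)=0$ occurs in the deformation space of a compact complex manifold, but never in that of a projective one. We also obtain a Kuranishi space which is not the germ of any algebraic scheme.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The small deformations of a compact complex manifold $X$ are parametrized by a germ of analytic space, its Kuranishi space $\Kur(X)$ \cite{Kuranishi}. It is natural to ask which germs arise in this way. One usually disregards smooth factors and says that two germs $G$ and $G'$ have the same \emph{singularity type}, written $G\sim G'$, if $G\times\C^a\cong G'\times\C^b$ for some $a$ and $b$.

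Vakil's \emph{Murphy's law} \cite{Vakil} states that every singularity type of a scheme of finite type over $\Z$ occurs, and already for projective surfaces. This leaves out singularities as simple as four lines through a point,
\begin{equation}\label{Qlambda}
Q_\lambda:=\{xy(y-x)(y-\lambda x)=0\}\subset(\C^2,0),\qquad\lambda\neq0,1,
\end{equation}
when the cross-ratio $\lambda$ is transcendental. In the same paper, Vakil singles out $Q_\pi$ and asks whether it is the singularity type of the deformation space of a compact complex manifold, and whether the manifold can be projective. A more basic question lies behind these. Kuranishi's construction is transcendental, but is its result always an algebraic germ?

The purpose of this paper is to answer these three questions. Set
\begin{equation}\label{E}
E(x):=e^{2i\pi x}.
\end{equation}
Our main result is Theorem \ref{main}: \emph{every germ defined by equations
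$$P(x_1,\dots,x_n,E(x_1),\dots,E(x_n))=0,$$
where the polynomials $P$ have integer coefficients, has the singularity type of the Kuranishi space of a simply connected compact complex manifold.} The base point is arbitrary and the germ need not be reduced. We deduce that
\begin{enumerate}[i)]
\item \emph{$Q_\pi$ occurs for a compact complex manifold} (Corollary \ref{corpi});
\item \emph{some Kuranishi spaces are not algebraic, even formally} (Corollary \ref{corWhitney}).
\end{enumerate}
Two limits complete the picture. The type $Q_\lambda$ occurs for a projective manifold only if $\lambda$ is algebraic (Theorem \ref{thmproj}). And only countably many $Q_\lambda$ occur at all (Proposition \ref{propcount}), so that Murphy's law cannot hold for all analytic germs.

The idea comes from Quantum Toric Geometry, introduced by Katzarkov, Lupercio, Meersseman and Verjovsky \cite{KLMV}. A classical toric variety is the quotient of an open subset of $\C^n$ by an algebraic subgroup of the torus, and such subgroups are rigid. In \cite{KLMV}, the subgroup is the image under $E$ of an arbitrary linear subspace, described by a Gale transform. The subspace moves, so the quotients have moduli, and monomials acquire irrational exponents. For suitable complex subspaces, the quotients are compact manifolds, the LVM manifolds of \cite{LV,Meersseman}. The exponential is what keeps this theory from being algebraic \cite[\S2]{KLMV}. We shall transfer that feature to Kuranishi spaces.

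One example is enough. For $\operatorname{Im}\tau>0$, consider the plane
$$\mathfrak h_\tau=\{s\in\C^3\mid s_1-s_3=\tau(s_2-s_3)\},$$
the subgroup $H_\tau=E(\mathfrak h_\tau)$ of $\T^3=(\C^*)^3$, and the LVM fourfold
$$N_\tau=(\C^2\setminus\{0\})^3/H_\tau.$$
It contains a diagonal rational curve $\Delta$. Another rational curve of the same degree crosses the three divisors at infinity at three parameters $t_1,t_2,t_3$. We will see that, in a suitable coordinate,
\begin{itemize}
\item if the curve is \emph{tangent} to $\Delta$, then $(t_1,t_2,t_3)$ lies in $\mathfrak h_\tau$;
\item if the curve \emph{meets $\Delta$ twice}, then $(t_1,t_2,t_3)$ lies in $H_\tau$.
\end{itemize}
Thus $\tau$ is a cross-ratio on the first curve, and two cross-ratios $x$, $y$ on the second one satisfy $y=x^\tau$. Blow-ups turn these incidences into features of a manifold that every deformation must keep. Since cross-ratios can also be added and multiplied, any exponential system can then be imposed.

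Let us finally situate the result. The encoding of arithmetic by incidences goes back to von Staudt and Mn\"ev \cite{Mnev}; see \cite{Shor} for normal forms of the kind used in Section \ref{germs}, and \cite{Lafforgue,LeeVakil} for schemes. Passing from a configuration to a manifold by blowing up is one of the steps of \cite{Vakil}, and rests on the stability theorems of Horikawa \cite{Horikawa}. Later pathologies, such as \cite{BP,Jelisiejew}, concern algebraic singularities. The non-algebraic germ of Corollary \ref{corWhitney} is a variant of Whitney's \cite{Whitney}. For LVM manifolds as torus bundles we refer to \cite{MV}, and for recent work on their cohomology to \cite{KLLM}. To our knowledge, no Kuranishi space was previously known to have a singularity type not defined over $\overline\Q$.

\section{Conventions on Deformations}\label{conventions}

In this section, we collect the facts from deformation theory that we need; general references are \cite{Schlessinger,Sernesi}. Manifolds are compact and connected, $T_Y$ is the holomorphic tangent sheaf, and $A$ denotes a local Artin $\C$-algebra with residue field $\C$.

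\subsection{Versal families}
A formal deformation of $Y$ over a complete local Noetherian $\C$-algebra $R$ is \emph{versal} if it has the following lifting property. Given a surjection $A'\to A$ and a deformation over $A'$, any way of inducing its restriction to $A$ from $R$ lifts to $A'$, together with the inducing isomorphism. We use three standard facts.
\begin{enumerate}[(V1)]
\item If the family is versal, then $R$ is a power series ring over $\widehat\OO_{\Kur(Y),0}$.
\item A family with smooth base and surjective Kodaira--Spencer map is versal.
\item Analytic germs with isomorphic completed local rings are isomorphic \cite{Artin}.
\end{enumerate}
Hence, to prove $\Kur(Y)\sim G$, it suffices to find a versal family whose base is formally smooth over $G$. We describe bases by their $A$-points.

\begin{lemma}\label{product}
If $H^0(Y_k,T_{Y_k})=0$ for all $k$, then a product of versal families of the $Y_k$ is a versal family of $\prod Y_k$.
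\end{lemma}

\begin{proof}
By the K\"unneth formula, the map $\bigoplus H^i(Y_k,T_{Y_k})\to H^i(T_{\prod Y_k})$ is bijective for $i=1$ and injective for $i=2$. Taking products is therefore a smooth morphism of deformation problems.
\end{proof}

\subsection{Blow-ups}
Let $Z\subset Y$ be a disjoint union of closed submanifolds of codimension at least two, and let $b:\tilde Y\to Y$ be the blow-up along $Z$.

\begin{lemma}[cf. \cite{Horikawa}]\label{blowup}
Blowing up is an equivalence between deformations of the pair $(Y,Z)$ and deformations of $\tilde Y$. The vector fields on $\tilde Y$ are the vector fields on $Y$ tangent to $Z$.
\end{lemma}

\begin{proof}
Deformations of the pair are locally trivial and are governed by $T_Y\langle Z\rangle=\ker(T_Y\to N_Z)$. The cokernel of $T_{\tilde Y}\to b^*T_Y$ is the sheaf $b^*N_Z/\OO(-1)$ on the exceptional divisor, whose derived direct image is $N_Z$. Hence $Rb_*T_{\tilde Y}=T_Y\langle Z\rangle$. So blowing up induces isomorphisms on infinitesimal automorphisms, first order deformations and obstruction spaces.
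\end{proof}

Say that $f:\Pn^1\to Y$ \emph{crosses} $Z$ if $f^{-1}(Z)$ is a finite set, the set of \emph{marks}, and $df$ is not tangent to $Z$ at any mark. Then $f$ lifts to a map $\tilde f:\Pn^1\to\tilde Y$, transverse to the exceptional divisor.

\begin{lemma}\label{lift}
Let $f$ cross $Z$, and let $(\mathcal Y,\mathcal Z)$ be a deformation of $(Y,Z)$ over $A$. The deformations of $\tilde f$ in the blow-up of $\mathcal Y$ along $\mathcal Z$ correspond bijectively to the deformations $f_A:\Pn^1_A\to\mathcal Y$ of $f$ for which each mark extends to an $A$-point mapped into $\mathcal Z$. These $A$-points are unique.
\end{lemma}

\begin{proof}
Let $t$ be such an $A$-point. Near $t$, the inverse image of the ideal of $\mathcal Z$ is contained in the ideal of $t$, and it contains a function whose reduction is a local coordinate. The two ideals are therefore equal. This gives the uniqueness of $t$ and, by the universal property of blowing up, a unique lift of $f_A$. Conversely, given a deformation of $\tilde f$, the inverse image of the exceptional divisor is defined near each mark by a function which reduces to a local coordinate. So it is an $A$-point.
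\end{proof}

\begin{proposition}\label{incidence}
Assume $\dim Y\geq3$. Let $f_1,\dots,f_r:\Pn^1\to Y$ be embeddings which cross $Z$ and whose lifts to $\tilde Y$ have disjoint images. Let $X$ be the blow-up of $\tilde Y$ along these images, and fix a versal family of $Y$. Then $X$ has a versal family whose base has the following $A$-points:
\begin{enumerate}[\rm i)]
\item an $A$-point of the base of the family of $Y$, with fibre $\mathcal Y$;
\item a deformation $\mathcal Z\subset\mathcal Y$ of $Z$;
\item deformations of the $f_k$ and of their marks, such that the marks are mapped into $\mathcal Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
These data are prorepresented by a closed subspace of a product of relative Douady spaces and spaces of maps. The data i) and ii) are versal for the pair $(Y,Z)$, hence for $\tilde Y$ by Lemma \ref{blowup}. By Lemma \ref{lift}, the data iii) are the deformations of the $\tilde f_k$. Since $\Pn^1$ is rigid, forgetting the parametrizations is a smooth map onto the deformations of the images. Apply Lemma \ref{blowup} once more.
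\end{proof}

\section{Exponential Germs}\label{germs}

In this section, we define the germs that will be realized and we break their equations into simple pieces.

\begin{definition}\label{defexp}
An \emph{exponential germ} is the germ, at any point of $\C^n$, of the complex space defined by finitely many equations
$$P(x_1,\dots,x_n,E(x_1),\dots,E(x_n))=0,\qquad P\in\Z[X_1,\dots,X_{2n}].$$
\end{definition}

Iterated exponentials and algebraic coefficients are obtained by adding variables. When $E$ does not appear, we recover the germs of \cite{Vakil}.

\begin{definition}\label{defgates}
An \emph{elementary system} consists of finitely many variables, each with a \emph{value} in $\C\setminus\{0,1\}$, and of finitely many equations, called \emph{gates}, which the values satisfy. Every variable occurs in a gate. Every gate involves distinct variables and has one of the forms
\begin{enumerate}[i)]
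\item $y=x$, \quad $y=1-x$, \quad or \quad $y=1/x$;
\item $z=xy$;
\item $y=x^\tau:=\exp(\tau\log x)$, for a given branch of $\log x$.
\end{enumerate}
In a gate of type iii), the value of $\tau$ has positive imaginary part and the values of $x$ and $y$ are different.
\end{definition}

An elementary system defines a germ of complex space at the point given by the values.

\begin{lemma}\label{normalform}
Every exponential germ is isomorphic to the germ of an elementary system.
\end{lemma}

\begin{proof}
Each variable adjoined below comes with equations which determine it as a holomorphic function of the earlier ones. So the germ does not change.

Firstly, we remove $E$. Adjoin $\iota$ with $\iota^2+1=0$ and value $i$, and $\xi$ with $\xi+1=0$ and the branch $\log(-1)=i\pi$. Put $x_0=0$ and take a positive integer $N$ larger than all the $|\operatorname{Im}x_j|$ at the base point. Adjoin $\tau_j$, $y_j$ for $0\leq j\leq n$, and $e_j$ for $1\leq j\leq n$, subject to
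$$\tau_j=2(x_j+N\iota),\qquad y_j=\xi^{\tau_j},\qquad e_jy_0=y_j.$$
Then $y_j=E(x_j+iN)$ and $e_j=E(x_j)$. The value of $y_j$ satisfies $0<|y_j|<1$. The germ is now defined by gates of type iii) and by integer polynomials, of degree at most $d$ say.

Secondly, we avoid the values $0$ and $1$. Rewrite the polynomials in the variables $w'=w+M$, where $M$ is an even integer so large that all values satisfy $|w'|>2$ and $|\arg w'|<\pi/4d$. Keep the old variable $w$, with the equation $w+M=w'$, only if it occurs in a gate of type iii). Each polynomial equation can be written $P=Q$, where $P$ and $Q$ are nonzero and have positive even coefficients. The constant $2$ is given by $h'=h$, $h'=1-h$ and $k=1/h$. Starting from $2$, compute $M$ and the coefficients by additions. Then multiply each coefficient by the variables of its monomial one at a time, and add the terms. Use a new variable for every intermediate result. All these results have real part greater than $1$. The equation $P=Q$ becomes a gate of type i).

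Thirdly, we remove additions. If the values of $u,v,w$ avoid $0$ and $1$, replace $u+v=w$ with
$$u=rw,\qquad v=r'w,\qquad r'=1-r.$$
The values of $r$ and $r'$ avoid $0$ and $1$ too. Finally, copies $y=x$ take care of variables which are repeated in a gate or occur in none.
\end{proof}

We denote by $[a,b,c,d]$ the image of $d$ under the M\"obius transformation sending $(a,b,c)$ to $(\infty,0,1)$.

\begin{example}\label{exgates}
The gates of types i) and ii) are the relations between cross-ratios of distinct points of a line. For the four points $\infty,0,1,x$, we have
$$x=[\infty,0,1,x],\qquad 1-x=[\infty,1,0,x],\qquad 1/x=[0,\infty,1,x].$$
For the five points $\infty,0,1,x,z$, we have
$$x=[\infty,0,1,x],\qquad z=[\infty,0,1,z],\qquad y=z/x=[\infty,0,x,z].$$
In each case, the germ of configurations of the points is the product of the germ of the gate with $(\mathrm{PGL}_2(\C),1)$.
\end{example}

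\section{LVM Manifolds and Irrational Monomials}\label{lvm}

We now turn to gates of type iii), which no configuration of points on a line can impose by itself. Throughout this section, we fix such a gate, with values $x_0,y_0,\tau_0$.

\subsection{A family of LVM fourfolds}
For $\operatorname{Im}\sigma>0$, set
\begin{equation}\label{weights}
(a_1,a_2,a_3)=(1,-\sigma,\sigma-1).
\end{equation}
These numbers have sum zero and generate $\Z+\sigma\Z$. Hence
\begin{equation}\label{hom}
(E(s_1),E(s_2),E(s_3))\in\T^3\longmapsto\sum a_js_j\in\C/(\Z+\sigma\Z)
\end{equation}
is a surjective homomorphism. Its kernel is the group $H_\sigma=E(\mathfrak h_\sigma)$ of the introduction, and it contains the scalars. Let the $j$-th factor of $\T^3$ act by homotheties on the $j$-th factor of $(\C^2\setminus\{0\})^3$. Then
\begin{equation}
N_\sigma=(\C^2\setminus\{0\})^3/H_\sigma\longrightarrow(\Pn^1)^3
\end{equation}
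is a principal bundle with group the elliptic curve $\C/(\Z+\sigma\Z)$. It is simply connected, because $H_\sigma$ is connected.

\begin{remark}
The group $H_\sigma$ is generated by the scalars and the subgroup $T\mapsto(E(\sigma T),E(T),1)$. So $N_\sigma$ is the LVM manifold of the configuration $(\sigma,\sigma,1,1,0,0)$, taken up to affine transformations as in \cite[\S8]{KLMV}. The modulus $\sigma$ is the shape of this triangle.
\end{remark}

The formula $[u]\mapsto[u,u,u]$ defines a curve $\Delta\subset N_\sigma$, which is a section above the diagonal of $(\Pn^1)^3$. We have
\begin{equation}\label{onDelta}
[h_1u,h_2u,h_3u]\in\Delta\iff(h_1,h_2,h_3)\in H_\sigma.
\end{equation}
All of this makes sense over $A$, for any $\sigma\in A$ deforming $\tau_0$.

To discard unwanted deformations, let $B$ be the blow-up of $(\Pn^1)^3$ at the points $(0,0,0)$, $(1,1,1)$ and $(\infty,\infty,\infty)$. Let $\varpi:Y_\sigma\to B$ be the pull-back of $N_\sigma$; it is the blow-up of $N_\sigma$ along three fibres. We still write $\Delta$ for the strict transform, and we set $Y=Y_{\tau_0}$.

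\begin{lemma}\label{versalY}
The family $(Y_\sigma)$ is versal for $Y$, and the only vector fields on $Y$ are the translations of the fibres.
\end{lemma}

\begin{proof}
A vector field on $\Pn^1$ is freely determined by its values at $0,1,\infty$. So $H^0(T_B)=H^1(T_B)=0$ by Lemma \ref{blowup}. We also have $H^1(\OO_B)=H^2(\OO_B)=0$ and $\varpi_*\OO_Y\cong R^1\varpi_*\OO_Y\cong\OO_B$. The Leray spectral sequence gives
$$H^0(\varpi^*T_B)=H^1(\varpi^*T_B)=0,\qquad H^1(\OO_Y)\cong\C.$$
From $0\to\OO_Y\to T_Y\to\varpi^*T_B\to0$, we deduce $H^i(T_Y)\cong H^i(\OO_Y)$ for $i=0,1$. The Kodaira--Spencer class of the family comes from a class in $H^1(\OO_Y)$, whose restriction to a fibre is that of the family of elliptic curves $\C/(\Z+\sigma\Z)$. It is therefore nonzero, and (V2) applies.
\end{proof}

Notice that two lifts to $Y_\sigma$ of a map $\Pn^1_A\to B$ differ by a map from $\Pn^1_A$ to an elliptic curve, that is, by a constant translation. We use this repeatedly.

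\subsection{The manifold of the gate}
Choose a point $p\in\Delta$ which does not lie above $0$, $1$ or $\infty$. Blow up $p$, and let $p'$ be the point where the strict transform of $\Delta$ meets the exceptional $\Pn^3$. Choose a line $m$ in this $\Pn^3$ through $p'$. Blow up $p'$, and then the strict transforms of $\Delta$ and $m$, which are now disjoint. Call the result $F$. We distinguish five smooth connected divisors in $F$:
\begin{itemize}
\item $D_\Delta$, the exceptional divisor above $\Delta$;
\item $D_{p'}$, the strict transform of the exceptional divisor above $p'$;
\item $D_j$ for $j=1,2,3$, the inverse image of the strict transform in $B$ of the divisor where the $j$-th coordinate is $\infty$.
\end{itemize}

\begin{lemma}\label{versalF}
The manifold $F$ has no nonzero vector field. It has a versal family with smooth base, obtained by varying $\sigma$, the point $p\in\Delta$ and the line $m$ through $p'$. Each of the five divisors $D$ extends over this family and satisfies $H^0(D,\OO_D(D))=0$.
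\end{lemma}

\begin{proof}
A vector field on $F$ comes from a translation of $Y$ vanishing at $p$, so it is zero.

Apply Proposition \ref{incidence} to the blow-up of $Y$ at $p$, the point $p'$ and the two curves through it. A deformation of $m$ stays in the exceptional divisor, which has degree $-1$ on it. Hence so does $p'$; this is the only role of $m$. By Lemma \ref{lift}, a deformation of the other curve is a deformation of $\Delta$ in $Y_\sigma$ passing through $p$, and $p'$ is its tangent direction there. Again by Lemma \ref{lift}, its projection to $(\Pn^1)^3$ passes through the three blown-up points. So this projection is given by three M\"obius transformations which agree at three points, and it is the diagonal. Thus the curve is a translate of $\Delta$. The remaining choices, namely $p$, $m$ and the parametrizations, are unobstructed. The base is therefore smooth. Changing the translate or the parametrizations does not change the deformation, so we may fix them by (V2).

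The divisors extend by construction. The normal bundles of $D_\Delta$ and $D_{p'}$ are negative on curves which cover them. The divisor $D_j$ is disjoint from $\Delta$, and its normal bundle is the pull-back of $\OO(-e)$ on the blow-up of $\Pn^1\times\Pn^1$ at a point, where $e$ is the exceptional curve. None of these bundles has a nonzero section.
\end{proof}

\subsection{Tangent and secant curves}
We consider maps $\Pn^1\to N_\sigma$ of degree one on each factor of $(\Pn^1)^3$. They have the form $[u]\mapsto[g_1u,g_2u,g_3u]$ with $g_j\in\mathrm{GL}_2$. The diagonal action of $\mathrm{GL}_2$ preserves $\Delta$, so we may change the coordinate simultaneously in the three factors. We call \emph{reference point} the point which was $\infty$ before such a change, and $t_j$ the parameter at which the $j$-th coordinate equals the reference point. The following computations are valid over any $A$.

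\begin{lemma}\label{tangent}
Put $p$ at $\infty$ and the reference point at $0$. A curve with given $t_1,t_2,t_3$ which is tangent to $\Delta$ at $p$, for the parameter $t=\infty$, exists if and only if $\sum a_jt_j=0$. It is then determined by one free parameter.
\end{lemma}

\begin{proof}
Tangency in $(\Pn^1)^3$ means that the $j$-th coordinate is $\kappa(t-t_j)$, with the same unit $\kappa$ for all $j$. In terms of $\epsilon=1/t$, the $j$-th component of the curve is then
$$h_j\,(\kappa(1-t_j\epsilon),\epsilon)\equiv h_j(1-t_j\epsilon)\,(\kappa,\epsilon)\pmod{\epsilon^2}$$
for some units $h_j$. By \eqref{onDelta}, the curve passes through $p$ if and only if $(h_j)\in H_\sigma$, and this determines the lift. It is tangent to $\Delta$ if and only if, moreover, $(1-t_j\epsilon)_j\in H_\sigma$ modulo $\epsilon^2$. This says that $(t_j)\in\mathfrak h_\sigma$. The free parameter is $\kappa$.
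\end{proof}

\begin{lemma}\label{secant}
Take two distinct points of $\Delta$, different from the reference point. Put them at $0$ and $\infty$, and the reference point at $1$. A curve with given $t_1,t_2,t_3$ which passes through them, for $t=0$ and $t=\infty$ respectively, exists if and only if $(t_1,t_2,t_3)\in H_\sigma$. It is then unique.
\end{lemma}

\begin{proof}
The $j$-th component of the curve must be $h_j\,(t/t_j,1)$. By \eqref{onDelta}, the conditions at $t=0$ and $t=\infty$ are $(h_j)\in H_\sigma$ and $(h_j/t_j)\in H_\sigma$. The first one determines the lift.
\end{proof}

Take $\sigma=\tau_0$. Lemma \ref{tangent} with $(t_1,t_2,t_3)=(\tau_0,1,0)$ gives a tangent curve. Lemma \ref{secant} with $(t_1,t_2,t_3)=(y_0,x_0,1)$ gives a secant curve; we choose its two points on $\Delta$ away from $p$ and from the three blown-up fibres. In both cases the $t_j$ are distinct. Hence, in $(\Pn^1)^3$, the tangent curve meets the diagonal only below $p$, with contact of order exactly two. The secant curve meets it only at the two chosen points, and is not tangent to it. The curves therefore lift to maps
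$$f^{\rm tan},\ f^{\rm sec}:\Pn^1\longrightarrow F.$$
The map $f^{\rm tan}$ misses the divisors above $\Delta$ and $m$. We give it four marks: $\infty$, where it crosses $D_{p'}$, and the $t_j$, where it crosses the $D_j$. We give $f^{\rm sec}$ five marks: $0$ and $\infty$, where it crosses $D_\Delta$, and the $t_j$, where it crosses the $D_j$. Define functions of the marks by
\begin{equation}\label{ratios}
\begin{aligned}
&\tau=[\infty,t_3,t_2,t_1]&&\text{on the tangent curve,}\\
&x=[\infty,0,t_3,t_2],\quad y=[\infty,0,t_3,t_1]&&\text{on the secant curve.}
\end{aligned}
\end{equation}
Here the symbols $0$ and $\infty$ name marks, which move along with the others.

\begin{proposition}\label{powergate}
Consider the deformations of $F$ in the family of Lemma \ref{versalF}, together with deformations of $f^{\rm tan}$, $f^{\rm sec}$ and of their nine marks, each mark being mapped into its divisor. This functor is smooth over the hypersurface
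$$y=x^\tau$$
in the germ of configurations of the nine marks.
\end{proposition}

\begin{proof}
By Lemma \ref{lift}, applied to the successive blow-ups, a deformation of $f^{\rm tan}$ is a curve in $N_\sigma$ tangent to $\Delta$ at $p$. In the same way, a deformation of $f^{\rm sec}$ is a curve meeting $\Delta$ at two $A$-points.

Fix the marks over $A$, and choose coordinates on the two source curves in which the marks called $0$ and $\infty$ are at $0$ and $\infty$. The condition of Lemma \ref{tangent} reads $t_1-t_3=\sigma(t_2-t_3)$, that is, $\sigma=\tau$. The condition of Lemma \ref{secant} reads
$$\log y-\sigma\log x\in2i\pi(\Z+\sigma\Z).$$
We use the branches for which the left side vanishes modulo the maximal ideal of $A$. As $\tau_0$ is not real, the only element of $\Z+\sigma\Z$ with zero reduction is $0$. So the second condition is $y=x^\sigma$.

Hence the deformations exist if and only if $y=x^\tau$. When they do, $\sigma$ is determined. The remaining data are $p$, $m$, $\kappa$ and the two points where the secant curve meets $\Delta$, and these are free.
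\end{proof}

\section{The Exponential Murphy's Law}\label{construction}

In this section, we assemble the gates into a single manifold.

\begin{theorem}\label{main}
For every exponential germ $G$, there exists a simply connected compact complex manifold $X$ such that $\Kur(X)\sim G$.
\end{theorem}

By Lemma \ref{normalform}, we may assume that $G$ is the germ of an elementary system.

\subsection{The construction}
We attach marked copies of $\Pn^1$ to the gates: one copy, as in Example \ref{exgates}, to each gate of type i) or ii), and the tangent and secant curves to each gate of type iii). Denote all these curves by $C_1,\dots,C_r$. Each occurrence of a variable in a gate is now the cross-ratio of an ordered quadruple of marks on one of the $C_k$. A given variable has at most one quadruple on a given curve.

We use three kinds of manifolds.
\begin{enumerate}[a)]
\item For each variable $x$, let $V_x$ be the blow-up of $\Pn^2$ at four points of a line $\ell$, whose cross-ratio is the value of $x$, and at a projective frame disjoint from $\ell$. Its \emph{distinguished divisors} are the four exceptional curves meeting $\ell$. By Lemma \ref{blowup}, moving the eight points freely gives a versal family.
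\item For each gate $g$ of type iii), let $F_g$ be the manifold of Section \ref{lvm}, with its five distinguished divisors and its versal family.
\item Let $W$ be the blow-up of $\Pn^3$ at a projective frame. It satisfies $H^1(T_W)=0$, so the trivial family is versal.
\end{enumerate}
None of them has a nonzero vector field. By Lemma \ref{product}, the product of these families is versal for
\begin{equation}
M=W\times\prod_xV_x\times\prod_gF_g.
\end{equation}

We define maps $f_k:C_k\to M$ factor by factor.
\begin{enumerate}[a)]
\item If $C_k$ carries a quadruple of $x$, it goes isomorphically onto the strict transform of $\ell$ in $V_x$, the four marks going to the four distinguished divisors in order.
\item If $C_k$ is the tangent or the secant curve of $g$, it goes to $F_g$ by $f^{\rm tan}$ or $f^{\rm sec}$.
\item The $C_k$ go isomorphically onto disjoint lines of $\Pn^3$ which avoid the frame.
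\end{enumerate}
All other components of $f_k$ are constant. Thanks to c), the $f_k$ are embeddings with disjoint images.

Let $t$ be a mark and let $w_t\in W$ be its image. For each factor $V_x$ or $F_g$, take the distinguished divisor to which $t$ has been assigned in a) or b), or the whole factor if there is none. Let $Z_t\subset M$ be the product of these submanifolds and of $\{w_t\}$. The points $w_t$ are distinct. So the $Z_t$ are disjoint, they have codimension at least three, and each $f_k$ crosses $Z=\bigcup Z_t$ exactly at its marks.

\begin{definition}\label{defX}
The manifold $X$ is obtained from $M$ by blowing up $Z$, and then the strict transforms of the curves $f_k(C_k)$.
\end{definition}

Every factor of $M$ is simply connected, hence so is $X$.

\subsection{The deformations}
We first check that the $Z_t$ have only the obvious deformations.

\begin{lemma}\label{Zt}
In the product family, every deformation of $Z_t$ over $A$ is the product of a unique $A$-point of $W$ deforming $w_t$ with the given extensions of the other factors of $Z_t$.
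\end{lemma}

\begin{proof}
Every distinguished divisor $D$ satisfies $H^0(\OO_D(D))=0$. By the K\"unneth formula, $H^0(Z_t,N_{Z_t})=T_{w_t}W$. We argue by induction on the length of $A$. Across a small extension with kernel $I$, a deformation of the stated form has a lift of the same form. All other lifts differ from that one by an element of $T_{w_t}W\otimes I$, and are obtained by moving the point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{incidence} and Lemma \ref{Zt}, the manifold $X$ has a versal family whose base $S$ has the following $A$-points: deformations of the marks, of the factors of $M$ in their versal families, of the points $w_t$, and of the components of the $f_k$. They are subject only to the condition that each mark is mapped to its point $w_t$ and into the divisors assigned to it.

Let $\Pi$ be the smooth germ of configurations of all the marks. Once the marks are fixed, the conditions in the different factors of $M$ are independent. So $S$ is a fibre product over $\Pi$, with one term for each factor. We go through these terms.

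A constant component of $f_k$ deforms to an arbitrary $A$-point, which contributes a smooth factor. In $W$, the parametrized lines deform freely and determine the $w_t$. This term is smooth over $\Pi$.

In $V_x$, by Lemma \ref{lift}, each quadruple of $x$ comes with a linear embedding $\Pn^1_A\to\Pn^2_A$ sending its four marks to the four points. The first of these embeddings can be chosen freely, as can the frame, and it determines the four points. Any other embedding must have the same line as image. So it exists if and only if its quadruple has the same cross-ratio as the first one, and it is then unique. This term is smooth over the subgerm of $\Pi$ where all quadruples of $x$ have the same cross-ratio.

In $F_g$, by Proposition \ref{powergate}, the term is smooth over the subgerm of $\Pi$ where the cross-ratios \eqref{ratios} satisfy the gate $g$.

Hence $S$ is smooth over the scheme-theoretic intersection $\Pi'$ of all these subgerms. On $\Pi'$, each variable has a well defined cross-ratio. These cross-ratios satisfy the gates of types i) and ii) by Example \ref{exgates}, and those of type iii) by definition of $\Pi'$. Conversely, a solution of the system over $A$ determines the marks on each $C_k$ up to a unique M\"obius transformation. So
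$$\Pi'\cong G\times(\mathrm{PGL}_2(\C),1)^r.$$
We conclude by (V1) and (V3).
\end{proof}

\begin{warning}
The dimension of $X$ grows with the number of gates. Moreover, $X$ is not K\"ahler as soon as there is a gate of type iii), since then $b_1(X)=0$ and $H^1(X,\OO_X)\neq0$. We make no claim about a fixed dimension, nor about non-projective K\"ahler manifolds.
\end{warning}

\section{Transcendental Singularities}\label{applications}

We can now answer the questions of the introduction.

\subsection{Four lines}
\begin{corollary}\label{corpi}
There exists a simply connected compact complex manifold $X$ with $\Kur(X)\sim\{xy(y-x)(y-\pi x)=0\}$.
\end{corollary}

\begin{proof}
The equations
$$\iota^2+1=0,\qquad2\iota w=x,\qquad xy(y-x)(y-E(w)+1)=0$$
define an exponential germ at $(x,y,w,\iota)=(0,0,0,i)$. It is the plane curve
$$xy(y-x)(y-e^{\pi x}+1)=0.$$
Its equation agrees with $q=xy(y-x)(y-\pi x)$ modulo $\mathfrak m^5$. The Jacobian ideal $J$ of $q$ is a complete intersection of two cubics, so the quotient by $J$ vanishes in degrees greater than $4$. Hence $\mathfrak m^5\subset\mathfrak m^2J$. By the finite determinacy theorem \cite[Theorem I.2.23]{GLS}, this inclusion implies that any function equal to $q$ modulo $\mathfrak m^5$ is carried to $q$ by a change of coordinates. So the germ is $Q_\pi$, and Theorem \ref{main} applies.
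\end{proof}

\subsection{A non-algebraic Kuranishi space}
\begin{corollary}\label{corWhitney}
There exists a simply connected compact complex manifold whose Kuranishi space is not isomorphic, analytically or formally, to the germ at a point of a scheme of finite type over $\C$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the germ $G$ of
$$xy(y-x)(y-tx)(y-E(t)x)=0$$
at $(x,y,t)=(0,0,i)$. By (V3), it suffices to show that no product $G\times\C^b$ is the germ of an algebraic scheme $V$.

Assume it is. Shrinking $V$, we may suppose that its singular locus $\Sigma$ is smooth and irreducible, and that the conormal sheaf of $\Sigma$ in $V$ is locally free of rank two. We may also suppose that the projectivized normal cone is an \'etale cover of $\Sigma$ of degree five inside the corresponding $\Pn^1$-bundle. These objects are algebraic. So the cross-ratios of the five points are regular functions on an \'etale neighbourhood of the base point in $\Sigma$. Two of them are $t$ and $E(t)$. Their differentials are proportional, so they are algebraically dependent. Since $t$ is not constant, this contradicts the transcendence of $E$.
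\end{proof}

\subsection{The projective case}
The tangent cone of $Q_\lambda\times\C^b$ consists of four hyperplanes in a pencil. Hence
$$j(\lambda)=\frac{(\lambda^2-\lambda+1)^3}{\lambda^2(\lambda-1)^2}$$
depends only on the singularity type of $Q_\lambda$, and it can be read off from the completed local ring. Notice also that a germ of type $Q_\lambda$ is, at every nearby point, either smooth or again of type $Q_\lambda$.

We use the openness of versality \cite{Bingener,Flenner}: the Kuranishi family is versal at every point $s$ close to the origin, so that the germ of its base at $s$ has the singularity type of the Kuranishi space of the fibre above $s$.

\begin{theorem}\label{thmproj}
There exists a projective manifold $X$ with $\Kur(X)\sim Q_\lambda$ if and only if $\lambda$ is algebraic.
\end{theorem}

\begin{proof}
If $\lambda$ is algebraic, then $Q_\lambda$ is a germ of a scheme of finite type over $\Z$, and this is a case of Vakil's theorem \cite{Vakil}.

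Assume that $\lambda$ is transcendental and that $X$ exists. Choose a finitely generated $\overline\Q$-subalgebra of $\C$ which contains $\lambda$ and over which $X$ is defined. After localizing, we get a smooth irreducible $\overline\Q$-variety $S$, a smooth projective family over $S$ and a non-constant function $\lambda_S$. We also get a point $s\in S(\C)$ with fibre $X$ and $\lambda_S(s)=\lambda$. This point is \emph{generic}, meaning that it lies on no proper $\overline\Q$-subvariety.

Any other generic point $s'$ is the image of $s$ under an automorphism of $\C$ over $\overline\Q$, and the fibre $X_{s'}$ is the corresponding conjugate of $X$. By GAGA, the algebraic and analytic deformations of a projective manifold over Artin rings are the same. So the completed local ring of $\Kur(X_{s'})$ is the conjugate of that of $\Kur(X)$, and $\Kur(X_{s'})\sim Q_{\lambda_S(s')}$.

Generic points are the complement of a countable union of proper subvarieties. We may thus choose $s'$ arbitrarily close to $s$ with $j(\lambda_S(s'))\neq j(\lambda)$. But then $X_{s'}$ is a fibre of the Kuranishi family of $X$ near the origin. By openness of versality, $\Kur(X_{s'})$ is smooth or of type $Q_\lambda$. This is a contradiction.
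\end{proof}

Finally, some restriction on the germ is needed in Theorem \ref{main}.

\begin{proposition}\label{propcount}
The set of $\lambda$ such that $Q_\lambda\sim\Kur(X)$ for some compact complex manifold $X$ is countable.
\end{proposition}

\begin{proof}
There are countably many closed smooth manifolds. On each of them, the space of complex structures is second countable for the $C^\infty$ topology. By Kuranishi's theorem \cite{Kuranishi}, every structure close enough to a given one is isomorphic to a fibre of its Kuranishi family. Hence countably many families, each versal at all points of its base, contain all compact complex manifolds as fibres. In each base, the points of type $Q_\lambda$ form an open subset of the singular locus. These open sets are disjoint for different values of $j(\lambda)$, so only countably many of them are non-empty.
\end{proof}

\end{document}
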